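\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{exam}[theo]{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\KK}{\mathbb K}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\val}{\operatorname{val}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\db}{\bar\partial}

\title{Stability of K\"ahler-Ricci flow in degenerating families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the long-time behavior of the K\"ahler-Ricci flow on the smooth fibers $X_\tau$ of a family of Fano varieties, uniformly as $\tau\to0$. The flow breaks into a finite chain of possibly singular K\"ahler-Ricci solitons, and passes from one to the next at times asymptotic to $s_i\log|\tau|^{-2}$. The solitons and the numbers $s_i$ are computed algebraically, by a continuous version of Langton's semistable reduction algorithm. We deduce a necessary and sufficient condition for the flow to be stable for all time under a deformation of complex structure, and a two-sided bound for its time of convergence.
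\end{abstract}
\maketitle

\setcounter{section}{-1}
\section{Introduction}

On a Fano manifold $X$, the normalized K\"ahler-Ricci flow
\begin{equation}\label{flow}
\frac{\partial\omega}{\partial t}=-\Ric(\omega)+\omega,\qquad \omega(0)\in2\pi c_1(X),
\end{equation}
exists for all time \cite{Ca}. Zhu \cite{Zhu} proved that K\"ahler-Einstein metrics and K\"ahler-Ricci solitons are stable under this flow, and used this to study the uniqueness of its limit. For a fixed $X$ the limit is now understood. The flow converges to a soliton on a Fano variety $Y(X)$ with klt singularities \cite{TZ,Ba,CW}. This variety is a two-step degeneration of $X$ \cite{CSW} and does not depend on the initial metric \cite{HL,WZ}. In fact $Y(Z)$ is defined algebraically for every klt Fano variety $Z$ \cite{BLXZ}. The first step minimizes an invariant whose minimum $h(Z)\le0$ vanishes exactly when $Z$ is K-semistable. For finer asymptotics on one K-semistable manifold, see \cite{As}.

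This paper concerns the remaining part of the stability problem, the dependence on the complex structure. It was studied in \cite{SW} near smooth K\"ahler-Einstein metrics, in \cite{TZZ} near smooth solitons, and in \cite{WZ} for more general limits. These results describe situations in which the flow stays near a single limit. But $h$ can jump in a family $X_\tau$, even a smooth one (see \cite[Section 5]{In}). Then the limits $t\to\infty$ and $\tau\to0$ do not commute, and we describe what lies between them.

All Fano varieties below are klt. Let $\cX\to\Delta$ be a projective $\mathbb Q$-Gorenstein family of Fano varieties over a disc, with $X_\tau$ smooth for $\tau\ne0$. A family of initial metrics $\omega_\tau(0)$, $\tau\neq0$, is called \emph{tame} if it satisfies the uniform bounds of Definition \ref{tame}. If $X_0$ is smooth, any family that extends smoothly over $\tau=0$ is tame. Tame families also exist when $X_0$ is singular (Appendix 3). Write $X_\tau(t)$ for the metric space $(X_\tau,\omega_\tau(t))$.

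\begin{theo}[Main Theorem]\label{main}
The family $\cX$ determines algebraically numbers $0=s_0<s_1<\dots<s_l<s_{l+1}=\infty$ and Fano varieties $Z_0=X_0,Z_1,\dots,Z_l$, with
\[
h(Z_0)<h(Z_1)<\dots<h(Z_l)=h(X_\tau)\qquad(0<|\tau|\ll1),
\]
which have the following property. For any tame family of initial metrics and any $\epsilon>0$, there is $\delta>0$ such that for $0<|\tau|<\delta$ and $0\le i\le l$,
\begin{equation}\label{mainest}
d_{GH}\big(X_\tau(t),Y(Z_i)\big)<\epsilon\quad\text{whenever}\quad s_i+\epsilon\le\frac{t}{\log|\tau|^{-2}}\le s_{i+1}-\epsilon .
\end{equation}
If $X_0$ is smooth and the initial metrics extend smoothly over $\tau=0$, the lower restriction on $t$ for $i=0$ can be replaced by $t\ge T(\epsilon)$.
\end{theo}

The algebraic procedure is as follows. The optimal degeneration of the central fiber gives a direction in which to modify the family. One follows that direction until a new central fiber with larger $h$ appears, and then repeats. The $Z_i$ are the successive central fibers and the $s_i$ are the times at which they appear. This is a continuous form of Langton's algorithm \cite{La}; compare \cite{AHH,BHLX,Od}.

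If the general fiber is K-semistable, then so is $Z_l$. The existence of a K-semistable filling is known \cite{LWX,BHLX,LXZ}. Theorem \ref{main} says that the flow finds one along a definite route, and at definite times. For instance, in the degeneration of $\PP^2$ to $\PP(1,1,4)$ the flow first approaches the orbifold soliton. It leaves for the Fubini-Study metric at time $(c^{-1}+o(1))\log|\tau|^{-2}$, where $c\approx3.77$ (Example \ref{example}). The theorem does not describe the flow inside the windows of length $o(\log|\tau|^{-2})$ around the transition times.

\begin{cor}\label{iff}
Suppose that $X_0$ is smooth and the initial metrics extend smoothly over $\tau=0$. Then
\[
\lim_{\tau\to0}\ \sup_{t\ge0}\ d_{GH}\big(X_\tau(t),X_0(t)\big)=0
\]
if and only if $h(X_\tau)=h(X_0)$ for all small $\tau$.
\end{cor}

For families over any base we prove that the time of convergence is comparable to the logarithm of the inverse distance to the locus where $h$ is smaller (Theorem \ref{time}). For K-semistable manifolds, this locus is the K-unstable locus.

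The main step is to rescale time by $\log|\tau|^{-2}$ and pass to a non-Archimedean limit of the $L^2$-norms on pluri-anticanonical sections. The limit is a path of models of the family. We show that it always moves in the direction of the optimal degeneration of its current central fiber, a rule which has at most one solution. The use of $L^2$-norms and of a slice in the Hilbert scheme comes from \cite{CSW}, and the path argument in the slice comes from \cite{LWX}. The use of Robinson's field to describe rescaled limits of symmetric spaces is also standard \cite{KT}.

Section 1 treats time intervals on which the energy hardly changes, and Section 2 treats the jumps. Theorem \ref{main} and Corollary \ref{iff} are proved in Section 3. Section 4 contains the estimate for the time of convergence. Three auxiliary lemmas are proved in the appendices.

\section{In case of small change of energy}

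Write $\omega=\sqrt{-1}\partial\db\varphi$, where $e^{-\varphi}$ is a metric on $-K_X$. We regard $e^{-\varphi}$ as a volume form and normalize its mass to be $1$. Define the Ricci potential $u$, the energy $E$ and a function $\theta$ by
\[
\frac{\omega^n}{\int_X\omega^n}=e^ue^{-\varphi},\qquad E=\int_Xu\,e^{-\varphi},\qquad\theta=u-E .
\]
With $\Delta=g^{i\bar j}\partial_i\partial_{\bar j}$, along \eqref{flow} we have
\begin{equation}\label{evol}
\dot\varphi=\theta,\qquad\dot u=\Delta u+\theta,\qquad\dot E=D:=\int_X(|\db\theta|^2-\theta^2)e^{-\varphi}\ge0 .
\end{equation}
Let $\cK(A)$ be the class of flows on $n$-dimensional Fano manifolds such that
\begin{equation}\label{bounds}
|u|+|\nabla u|+|\Delta u|+C_S\le A
\end{equation}
for all $t\ge0$, where $C_S$ is the Sobolev constant. By Perelman's estimates and the uniform Sobolev inequality \cite{ST,Ye,Zh,Ji}, a bound \eqref{bounds} at $t=0$ implies one for all $t$, with a constant depending only on $n$ and the initial bound.

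Fix an integer $m$. On $V=H^0(X,-mK_X)\cong\C^{N+1}$ put
\[
\langle\sigma,\sigma'\rangle_t=\int_X\sigma\overline{\sigma'}\,e^{-(m+1)\varphi_t},\qquad\frac d{dt}\langle\sigma,\sigma'\rangle_t=-\langle\Theta_t\sigma,\sigma'\rangle_t .
\]
The operator $\Theta_t$ so defined is self-adjoint, and $\|\Theta_t\|_t\le C(m,A)$ by \eqref{evol}.

Only finitely many Hilbert polynomials occur, and we fix one. Let $\overline\cH$ be the closure, in the Hilbert scheme of $\PP^N$, of the locus of Fano manifolds embedded by $|-mK|$. Let $\cH\subset\overline\cH$ be the open subset of normal klt varieties that are projectively normal and embedded by a complete linear system. Since the fibers are integral, the relation $\cO(1)\cong-mK$ extends from the smooth fibers. So the universal family is a $\mathbb Q$-Gorenstein family of Fano varieties over the normalization of $\cH$. We embed
\[
\overline\cH\subset\PP(M),\qquad M=\textstyle\bigwedge^p\operatorname{Sym}^d\C^{N+1},
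\]
by taking the determinant of the degree $d$ part of the ideal, $d\gg0$.

We use the following two known theorems.

\begin{theo}[{\cite[Theorems 1.2, 1.3, 1.5]{CW}, \cite[Section 3]{CSW}}]\label{compact}
Let $m$ be sufficiently divisible, depending on $n$ and $A$. Take flows $X_j$ in $\cK(A)$, times $t_j\ge2$, and orthonormal bases of $V_j$ at these times. Then a subsequence of the Hilbert points converges to some $Z\in\cH$. The metrics converge in the Gromov-Hausdorff sense to the completion of $(Z_{\rm reg},\omega_Z)$, whose singular set has real codimension at least $4$. On $Z_{\rm reg}$ the metrics $\varphi_j$, the functions $u_j$ and the basis sections converge smoothly. The sections are uniformly bounded, no volume is lost, and $\varphi_Z$ is a bounded metric on $-K_Z$.
\end{theo}

A \emph{special degeneration} of a Fano variety $Z$ is a finitely generated filtration of its anticanonical ring of the following kind. The graded ring is the anticanonical ring of a Fano variety $W$, and the grading is given by the canonical weights of a real vector $\xi$ in the Lie algebra of a torus acting on $W$. Put
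\[
H(W,\xi)=\log\int_\R e^{-\lambda}\,\mathrm{DH}(d\lambda),
\]
where $\mathrm{DH}$ is the limiting distribution of the weights on $H^0(W,-rK_W)$ divided by $r$. Let $h(Z)$ be the infimum of $H$ over all special degenerations of $Z$. This makes sense over any algebraically closed field of characteristic zero. It is unchanged by an extension of such fields, as one sees by spreading out and specializing.

\begin{theo}\label{alg}
\begin{enumerate}
\item \cite[Theorems 1.2, 1.3, 1.6]{HL}, \cite[Theorems 1.1, 1.2]{BLXZ}. The infimum is attained by a unique special degeneration, called \emph{optimal}. It is characterized by the K-semistability of $(W,\xi)$. The pair $(W,\xi)$ has a unique K-polystable equivariant special degeneration $Y(Z)$, which over $\C$ carries a soliton.
\item \cite[Theorem 6.4]{BLXZ}. The function $h$ is constructible and lower semicontinuous in families. In particular it takes finitely many values on $\cH$, and the sets $\{h\le c\}\subset\cH$ are Zariski closed.
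\item \cite{BW}. If $Y$ carries a soliton with vector field $\xi$, then $(Y,\xi)$ is K-polystable, the group $\Aut(Y,\xi)$ is reductive, and the soliton is unique up to this group. The measure $\mathrm{DH}$ is the push-forward of the normalized volume form by $\theta$. Hence $E=H(Y,\xi)=h(Y)$.
\item \cite{DS,CSW,HL}. Along the flow on a Fano manifold $X$, the energy increases to $h(X)$ and the metrics converge to $Y(X)$.
\end{enumerate}
\end{theo}

By uniqueness, the optimal degeneration commutes with field extensions.

Let $Y\in\cH$ be a soliton embedded by an orthonormal basis. Its \emph{weight matrix} $\Lambda$ is the matrix of the canonical action of $\xi$ on $H^0(Y,-mK_Y)$. Let $G\subset GL(N+1)$ be the centralizer of $\Lambda$, put $U=G\cap U(N+1)$, and let $M=\bigoplus M_\nu$ be the eigenspace decomposition for $\Lambda$.

Given flows $X_j$ in $\cK(A)$, we call intervals $I_j=[a_j,b_j]$ with $2\le a_j\le b_j\le\infty$ a \emph{plateau} if
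\[
E_j(b_j)-E_j(a_j-1)\to0 .
\]
No bound on the lengths is assumed. The result of this section is that a flow cannot drift along a plateau.

\begin{theo}\label{plateau}
Let $I_j$ be a plateau. After passing to a subsequence, there are a soliton $Y\in\cH$ with diagonal weight matrix $\Lambda$, and decompositions $V_j=\bigoplus_\lambda V_{j,\lambda}$ independent of $t$ and indexed by the eigenvalues of $\Lambda$, such that the following hold uniformly for $t\in I_j$.
\begin{enumerate}
\item The summands are asymptotically orthogonal, and $\frac d{dt}\log\|\sigma\|_t^2=-\lambda+o(1)$ for $0\ne\sigma\in V_{j,\lambda}$.
\item Let $x_j(t)$ be the Hilbert point of $X_j$ in a basis formed from orthonormal bases of the summands at time $t$. Then $\dist(x_j(t),U\cdot Y)\to0$.
\item $X_j(t)\to Y$ in the Gromov-Hausdorff sense, and $E_j(t)\to h(Y)$.
\end{enumerate}
\end{theo}

We first examine a single sequence of times.

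\begin{lem}\label{almost}
In Theorem \ref{compact}, suppose that $E_j(t_j)-E_j(t_j-1)\to0$. Then $Z$ is a soliton and $E_j(t_j)\to h(Z)$. Moreover $\Theta_j(t_j)$ converges to the weight matrix of $Z$, and $\|\dot\Theta_j(t_j)\|\to0$.
\end{lem}

\begin{proof}
The inequality $\partial_t|\db u|^2\le\Delta|\db u|^2+|\db u|^2$, an integration by parts and \eqref{bounds} give $\dot D\le C$. Since the integral of $D_j$ over $[t_j-1,t_j]$ tends to zero, $D_j(t_j)\to0$.

The operator $P=-\Delta+g^{i\bar j}u_i\partial_{\bar j}$ is self-adjoint on $L^2(e^{-\varphi})$ and satisfies Futaki's identity $\|\bar\nabla\bar\nabla f\|^2=\langle P(P-1)f,f\rangle$. So its spectrum on functions of mean zero lies in $[1,\infty)$. Also $D=\langle(P-1)\theta,\theta\rangle$. Split $\theta=\theta'+\theta''$ into the spectral parts with $P\le2$ and $P>2$. Then
\[
\|\theta''\|^2\le D,\qquad\|(P-1)\theta'\|^2\le D,\qquad\|\bar\nabla\bar\nabla\theta'\|^2\le2D .
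\]
Hence on $Z_{\rm reg}$ the limit satisfies
\begin{equation}\label{sol}
\bar\nabla\bar\nabla\theta=0,\qquad\Delta\theta+\theta=|\db\theta|^2 .
\end{equation}
Thus $Z$ is a soliton, and $\theta$ is the Hamiltonian for the canonical lift of its vector field. The energies converge because $u_j$ is bounded, and the limit is $h(Z)$ by Theorem \ref{alg}(3).

Let $\Lambda$ be the weight matrix of $Z$. Pulling back $\varphi_Z$ by the flow of the soliton field gives a path with $\dot\varphi=\theta$ and $\ddot\varphi=|\db\theta|^2$ at $t=0$. By naturality its inner products are $\langle e^{-t\Lambda}\cdot,\cdot\rangle$. For any path,
\begin{align*}
\langle\Theta\sigma,\sigma'\rangle&=(m+1)\int\dot\varphi\,\sigma\overline{\sigma'}e^{-(m+1)\varphi},\\
\langle(\Theta^2-\dot\Theta)\sigma,\sigma'\rangle&=\int\big((m+1)^2\dot\varphi^2-(m+1)\ddot\varphi\big)\sigma\overline{\sigma'}e^{-(m+1)\varphi}.
\end{align*}
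Along our flows, $\dot\varphi_j=\theta_j$ and $\ddot\varphi_j=\Delta\theta_j+\theta_j-D_j$ are bounded. By \eqref{sol} they converge on $Z_{\rm reg}$ to $\theta$ and $|\db\theta|^2$. Therefore $\Theta_j\to\Lambda$ and $\Theta_j^2-\dot\Theta_j\to\Lambda^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{plateau}]
Lemma \ref{almost} applies to every choice of $t_j\in I_j$. So $\dot\Theta_j\to0$ uniformly on $I_j$, and every limit of the spectra of $\Theta_j(t_j)$ is the spectrum of a weight matrix.

There are only countably many such spectra, as observed in \cite{CSW}. Indeed, $\xi$ is the unique minimizer of the strictly convex function $H(Y,\cdot)$ on the real Lie algebra of the torus it generates. This function is determined by the multigraded Hilbert series of $Y$, and there are countably many of those. Pass to a subsequence along which the spectrum at time $a_j$ converges to that of a diagonal matrix $\Lambda$. Then the spectrum converges to it uniformly on $I_j$. Otherwise the intermediate value theorem would produce limit spectra at every small distance from it.

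Now Lemma \ref{split} in Appendix 1 gives decompositions whose summands are uniformly close to the spectral subspaces of $\Theta_j(t)$. This proves (1).

Choose the bases in (2) continuously in $t$. Then $x_j(t)=g_j(t)x_j(a_j)$ with $g_j$ a continuous path in $G$. By (1) and Lemma \ref{almost}, every limit of points $x_j(t_j)$ is a soliton, embedded by an orthonormal basis, with weight matrix $\Lambda$. In particular it lies in some $\PP(M_\nu)$. We may assume that $x_j(a_j)\to Y\in\PP(M_\nu)$.

The stabilizer of $Y$ in $G$ is an extension of $\Aut(Y,\xi)$ by the scalars, so it is reductive. Apply Lemma \ref{slice} in Appendix 2 to $Y\in\PP(M_\nu)$, obtaining $\Omega$ and $q$. Suppose that (2) fails. Then for a small $\rho>0$ and a subsequence, there is a first time $t_j$ with $\dist(x_j(t_j),U\cdot Y)=\rho$. Let $y_j(t)$ be the projection of $x_j(t)$ to $\PP(M_\nu)$. If $\rho$ is small enough, $\dist(x_j(t),y_j(t))\to0$ uniformly on $[a_j,t_j]$, and $y_j(t)\in\Omega$ there. Since the projection is $G$-equivariant,
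\[
q(y_j(t_j))=q(y_j(a_j))\to0 .
\]
So a limit $Y'$ of $x_j(t_j)$ satisfies $q(Y')=0$, and a one-parameter subgroup of $G$ degenerates $Y'$ to a point of $G\cdot Y$.

This is an equivariant special test configuration of $(Y',\xi)$. Its modified Futaki invariant vanishes, because the central fiber is a soliton. By K-polystability $(Y',\xi)\cong(Y,\xi)$, and by uniqueness of solitons the isomorphism can be chosen isometric. It then preserves the $L^2$-norms, so $Y'\in U\cdot Y$. This contradicts $\dist(Y',U\cdot Y)=\rho$ and proves (2). Assertion (3) follows from (2), Theorem \ref{compact} and the uniqueness of solitons.
\end{proof}

\section{In case of jumps of energy}

Let $F$ be an algebraically closed field with a surjective valuation $\val:F^*\to\R$, valuation ring $\cO_F$, and residue field $k\supset\C$. Let $X\in\cH(F)$ and $V=H^0(X,\cO(1))$. A \emph{norm} on $V$ is a function of the form
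\[
\chi\Big(\sum c_\alpha\sigma_\alpha\Big)=\min_\alpha\val c_\alpha
\]
for some basis $(\sigma_\alpha)$, which is then called orthonormal. The distance between two norms is the supremum of their difference on $V\setminus\{0\}$. Writing the Hilbert point of $X$ in an orthonormal basis and reducing it gives a point $X_\chi\in\overline\cH(k)$, well defined up to $GL(N+1,k)$. We call $\chi$ a \emph{Fano model} if $X_\chi\in\cH(k)$.

\begin{defi}\label{langton}
A \emph{Langton path} is a continuous path $\chi_s$, $s\ge0$, of Fano models with the following property. For each $s$ there is an orthonormal basis $(\sigma_\alpha)$ for $\chi_s$ whose reduction is compatible with the optimal filtration of $H^0(X_{\chi_s},-mK)$, say with weights $w_\alpha$, such that for all small $r\ge0$,
\begin{equation}\label{germ}
\chi_{s+r}\Big(\sum c_\alpha\sigma_\alpha\Big)=\min_\alpha(\val c_\alpha+rw_\alpha).
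\end{equation}
\end{defi}

\begin{lem}\label{unique}
If \eqref{germ} holds for one such basis, it holds for every such basis when $r$ is small. A Langton path is determined by $\chi_0$.
\end{lem}

\begin{proof}
Let $\sigma'_\alpha=\sum g_{\alpha\beta}\sigma_\beta$ be another such basis, ordered to have the same weights. Then $\val g_{\alpha\beta}\ge0$, with strict inequality if $w_\beta<w_\alpha$. So $\val g_{\alpha\beta}+rw_\beta\ge rw_\alpha$ for small $r$. The same holds for the inverse matrix, hence the two formulas define the same norm. It follows that two Langton paths which agree at $s$ agree slightly beyond $s$. The set where they agree is also closed.
\end{proof}

Now take flows $X_j$ in $\cK(A)$, numbers $L_j\to\infty$, and a nonprincipal ultrafilter $\mathcal U$. On the ring of complex sequences with $|c_j|\le e^{O(L_j)}$ put
\[
\val(c_j)=-\lim_{\mathcal U}\frac{\log|c_j|^2}{L_j}.
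\]
The quotient by the ideal $\{\val=\infty\}$ is Robinson's field $F$. It is algebraically closed and spherically complete, with value group $\R$ \cite{Lu}. We write $\varpi^r$ for the element $(e^{-rL_j/2})$ of valuation $r$.

Orthonormal bases at time $0$ identify each $V_j$ with $\C^{N+1}$, and the Hilbert points define $X\in\overline\cH(F)$. On $V=F^{N+1}$ put
\begin{equation}\label{chi}
\chi_s(\sigma)=-\lim_{\mathcal U}\frac{\log\|\sigma_j\|^2_{sL_j}}{L_j}.
\end{equation}
Since $\Theta_j$ is bounded, this is well defined and Lipschitz in $s$. If $t_j/L_j\to s$, orthonormal bases at times $t_j$ give an orthonormal basis for $\chi_s$.

We say that a point $x$ over an extension of $\C$ \emph{specializes} to a complex point $y$ if every homogeneous complex polynomial vanishing at $x$ vanishes at $y$. For a sequence of complex points $x_j$, both the associated $F$-point and its reduction specialize to $\lim_{\mathcal U}x_j$. As $\cH$ is open in $\overline\cH$, Theorem \ref{compact} shows that $X\in\cH(F)$ and that every $\chi_s$ is a Fano model.

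\begin{theo}\label{limit}
After passing to a subsequence before choosing $\mathcal U$, the path \eqref{chi} is a Langton path. There are $0=s_0<\dots<s_l<s_{l+1}=\infty$ and $e_0<\dots<e_l$ with the following properties.
\begin{enumerate}
\item $h(X_{\chi_s})=e_i$ for $s_i\le s<s_{i+1}$, and $e_l=h(X)$.
\item There is a plateau $[a_j,b_j]$ with $a_j/L_j\to s_i$ and $b_j/L_j\to s_{i+1}$. Its limit soliton $Y_i$ has $h(Y_i)=e_i$.
\item Let $\Lambda$ be the weight matrix of $Y_i$. The central fiber of the optimal degeneration of $X_{\chi_{s_i}}$ has weights $\Lambda$ in degree $m$, and in a suitable weight basis it specializes to $Y_i$.
\end{enumerate}
\end{theo}

The next lemma recognizes optimal degenerations. Given a diagonal matrix $\Lambda$, the \emph{initial degeneration} of a point $[\sum x_\nu]\in\PP(M)$ is its nonzero component of lowest weight $\nu$. On Hilbert points this is the passage to the initial ideal.

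\begin{lem}\label{recognize}
Let $Y$ be a soliton with diagonal weight matrix $\Lambda$. Let $Z$ be a point of $\cH$ over an algebraically closed extension of $\C$, and suppose that its initial degeneration $W$ specializes to $Y$. Then the filtration generated by giving the coordinates the weights $\Lambda$ is the optimal degeneration of $Z$, and $h(Z)=h(Y)$.
\end{lem}

\begin{proof}
By openness $W$ lies in $\cH$. Thus $Z$ and $W$ have the same Hilbert function, and the graded ring of the filtration is the anticanonical ring of $W$. The Zariski closure of $W$ in $\cH$ is irreducible, contains $Y$, and is fixed pointwise by the torus generated by $\Lambda$. The weights of $\Lambda$ on $H^0(\cO(r))$ are constant along it for every $r$. So is the shift between the action on $\cO(1)$ and the canonical action on $-mK$, and this shift is zero at $Y$. Hence the filtration is a special degeneration with $H=h(Y)$.

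On the other hand, $W$ lies in the closure of the orbit of $Z$. Lower semicontinuity gives $h(Z)\ge h(W)\ge h(Y)$. So the filtration attains the infimum.
\end{proof}

\begin{proof}[Proof of Theorem \ref{limit}]
The functions $E_j$ are monotone and uniformly bounded. By Helly's theorem we may assume that $E_j(sL_j)\to e(s)$ for all $s>0$. At a point of continuity of $e$, Lemma \ref{almost} shows that $e(s)$ is a value of $h$ on $\cH$. There are finitely many such values, so $e$ is a step function. Let $s_1,\dots,s_l$ be its jumps and $e_i$ its value on $(s_i,s_{i+1})$. A diagonal argument gives the plateaus in (2), and we pass to a subsequence for which Theorem \ref{plateau} holds on each of them.

Fix $i$, and let $Y_i\in\PP(M_\nu)$ and $\Lambda=\operatorname{diag}(\lambda_\alpha)$ be given by that theorem. Let $(\sigma_\alpha)$ be the basis of $V$ defined by the bases of Theorem \ref{plateau}(2) at the times $a_j$. Integrating Theorem \ref{plateau}(1) gives
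\begin{equation}\label{segment}
\chi_{s_i+r}\Big(\sum c_\alpha\sigma_\alpha\Big)=\min_\alpha(\val c_\alpha+r\lambda_\alpha),\qquad0\le r<s_{i+1}-s_i .
\end{equation}

Let $[\sum_\mu x_\mu]$, with $x_\mu\in M_\mu\otimes F$, be the Hilbert point of $X$ in this basis. In the basis $(\varpi^{-r\lambda_\alpha}\sigma_\alpha)$, which is orthonormal for $\chi_{s_i+r}$, it becomes $[\sum\varpi^{r\mu}x_\mu]$. For $r>0$, this basis differs by an element of $G(\cO_F)$ from the one defining the points $x_j((s_i+r)L_j)$. These points approach $\PP(M_\nu)$, and $G(\cO_F)$ preserves the valuation of each component. Hence
\begin{equation}\label{dominant}
\val x_\nu+r\nu\le\val x_\mu+r\mu\qquad\text{for all $\mu$ and all }0<r<s_{i+1}-s_i .
\end{equation}
For $\mu\ne\nu$ the two sides are affine in $r$ with different slopes. So the inequality is strict on the open interval. At $r=0$ it still holds, and it is strict for $\mu<\nu$.

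Let $W$ be the reduction of $[x_\nu]$. We have shown that $X_{\chi_s}=W$ for $s_i<s<s_{i+1}$, and that $W$ is the initial degeneration of $X_{\chi_{s_i}}$. After changing the basis by an element of $G(\cO_F)$, which does not affect \eqref{segment}, we may assume that $W$ specializes to $Y_i$. Apply Lemma \ref{recognize} to $Z=X_{\chi_{s_i}}$ and to $Z=W$. It shows that, for $s_i\le s<s_{i+1}$, the weights $\lambda_\alpha$ define the optimal filtration of $X_{\chi_s}$ and $h(X_{\chi_s})=e_i$. With \eqref{segment}, this proves that $\chi_s$ is a Langton path. It also proves (3) and the first part of (1).

Finally let $i=l$. Then \eqref{dominant} holds for all $r>0$, so $x_\mu=0$ for $\mu<\nu$. Thus $[x_\nu]$ is the initial degeneration of $X$ itself, and it specializes to $Y_l$. Lemma \ref{recognize}, applied over $F$, gives $h(X)=e_l$.
\end{proof}

\section{Uniqueness of the chain of solitons}

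We return to the family $\cX\to\Delta$, and shrink the disc when necessary. Let $\varphi_{FS}$ be a metric on $-K_{\cX/\Delta}$ induced by a Fubini-Study metric under a pluri-anticanonical embedding.

\begin{defi}\label{tame}
Initial metrics $\omega_\tau(0)=\sqrt{-1}\partial\db\varphi_\tau$, $\tau\ne0$, are \emph{tame} if they satisfy \eqref{bounds} and $|\varphi_\tau-\varphi_{FS}|\le A$, with $A$ independent of $\tau$.
\end{defi}

The flows of a tame family lie in one class $\cK(A')$. Take $m$ sufficiently divisible. A holomorphic frame $(\sigma_\alpha)$ for the bundle of spaces $H^0(X_\tau,-mK)$ gives a holomorphic map $x:\Delta\to\cH$. Its Gram matrices at time $0$ are uniformly bounded above and below. The upper bound is immediate from tameness. For the lower bound, integrate only over a small neighborhood of a smooth point of $X_0$.

Let $\KK=\C((\tau^\R))$ be the field of Hahn series, with $\val\tau=1$. It is algebraically closed and spherically complete, with residue field $\C$. The map $x$ is a point of $\cH(\KK)$. Let $\chi^0$ be the norm for which the frame is orthonormal. Its reduction is $X_0$.

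\begin{theo}\label{descent}
There is a unique Langton path $\chi^\KK_s$ over $\KK$ starting at $\chi^0$. The function $h(X_{\chi^\KK_s})$ is nondecreasing, with finitely many jumps $s_1<\dots<s_l$. These numbers, with $s_0=0$ and the complex varieties $Z_i=X_{\chi^\KK_{s_i}}$, satisfy Theorem \ref{main}.
\end{theo}

As they are characterized by \eqref{mainest}, the numbers $s_i$ and the limit spaces $Y(Z_i)$ do not depend on the sufficiently divisible integer $m$.

\begin{proof}[Proof of Theorems \ref{descent} and \ref{main}]
Take a tame family and any sequence $\tau_j\to0$. Apply Theorem \ref{limit} with $L_j=\log|\tau_j|^{-2}$.

\emph{Step 1: the path is defined over $\KK$.} Choose logarithms of the $\tau_j$. Sending $f(\tau)\tau^r$ to $(f(\tau_j)e^{r\log\tau_j})$ embeds in $F$ the field generated by convergent power series and real powers of $\tau$, and preserves valuations. The field $\KK$ is an immediate extension of that field. Since $F$ is algebraically closed and spherically complete, of residue characteristic zero, the embedding extends to $\KK$ by Kaplansky's theorem \cite{Ka}. By the bounds on the Gram matrices, $\chi_0$ is the extension of $\chi^0$ to $F$.

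Suppose that $\chi_s$ has an orthonormal basis over $\KK$. The optimal filtration of its reduction is defined over $\C$, so we may choose this basis compatible with it. By Lemma \ref{unique}, $\chi_{s+r}$ is defined over $\KK$ for small $r\geq0$.

The set of $s$ for which $\chi_s$ is defined over $\KK$ is also closed. Indeed, an ultrametric norm on a finite-dimensional space over the spherically complete field $\KK$ has an orthonormal basis, and extension of norms to $F$ preserves distances. Hence the whole path comes from a Langton path $\chi_s^\KK$, which is unique by Lemma \ref{unique}. By Theorem \ref{limit}(1), the numbers $s_i$ in that theorem are the jumps of $h$ along $\chi_s^\KK$. In particular they depend neither on the sequence nor on the metrics.

\emph{Step 2: $Y_i=Y(Z_i)$.} Let $(W_i,\xi)$ be the central fiber of the optimal degeneration of $Z_i$, embedded by a weight basis over $\C$. By Theorem \ref{limit}(3), its weight matrix is that of $Y_i$, and some point of $G(k)\cdot W_i$ specializes to $Y_i$. So $Y_i$ lies in the closure of the complex orbit $G\cdot W_i$. By Lemma \ref{slice}, a one-parameter subgroup of $G$ degenerates $W_i$ to a point of $G\cdot Y_i$. Since $(Y_i,\xi)$ is K-polystable, Theorem \ref{alg}(1) gives $Y_i\cong Y(Z_i)$.

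\emph{Step 3: the last interval.} Each closed set $\{h\le c\}$ either contains $x(\Delta)$ or has discrete preimage in $\Delta$. Therefore $h(X_\tau)=h(X)=e_l$ for all small $\tau\ne0$. By Theorem \ref{alg}(4), $E_j(t)\le e_l$ for all $t$. So the last plateau can be extended to $[a_j,\infty)$, and Theorem \ref{plateau} gives uniform convergence to $Y_l$ on this whole half-line.

We have now proved \eqref{mainest} along a subsequence of an arbitrary sequence $\tau_j\to0$. This proves \eqref{mainest}.

\emph{Step 4: the first interval.} Suppose that $X_0$ and the family of initial metrics are smooth. Then $E_j(T)$ converges to the energy of $X_0(T)$ for every fixed $T$, and the latter tends to $h(X_0)=e_0$ as $T\to\infty$. So the first plateau can be extended to begin at any times $T_j\to\infty$. Theorem \ref{plateau} gives the last assertion of Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{iff}]
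If $h(X_\tau)=h(X_0)$, then $l=0$. For $t\ge T(\epsilon)$ both flows are $\epsilon$-close to $Y(X_0)$, and on $[0,T(\epsilon)]$ the flow depends smoothly on $\tau$.

Otherwise $l\ge1$, and for large $t$ the two flows are close to $Y(Z_l)$ and $Y(X_0)$. These solitons have different energies, so they are not isometric. Indeed, $u$ is a Lipschitz function whose Laplacian is $n$ minus the scalar curvature. Since the singular set has codimension at least $4$, the Riemannian metric determines $u$ and hence $E$.
\end{proof}

\begin{exam}\label{example}
Let $\cX=\{x_0x_2-x_1^2=\tau y\}\subset\PP(1,1,1,2)\times\Delta$. Then $X_\tau\cong\PP^2$ for $\tau\ne0$, and $X_0\cong\PP(1,1,4)$. Choose a basis $(\sigma_\alpha)$ of $H^0(\PP^2,\cO(3m))$ compatible with the order of vanishing along the conic $x_0x_2=x_1^2$, with orders $\mu_\alpha$. Then $(\tau^{-\mu_\alpha}\sigma_\alpha)$ is a frame. The numbers $\mu_\alpha/m$ are asymptotically distributed on $[0,\frac32]$ with density proportional to $3-2z$.

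The toric surface $X_0$ carries a soliton \cite{BB}. By the symmetry $x_0\leftrightarrow x_2$, its weights are $-c(\mu_\alpha-m)$ for some $c$. Minimizing $H$ gives
\[
\int_0^{3/2}(z-1)(3-2z)e^{cz}\,dz=0 .
\]
Thus $c\approx3.77$ is the positive root of $(4-c)e^{3c/2}=3c^2+5c+4$. The Langton path is diagonal in the basis $(\sigma_\alpha)$, with
\[
\chi_s(\sigma_\alpha)=(1-cs)\mu_\alpha+cms\qquad(0\le s\le1/c).
\]
Its reduction is $X_0$ for $s<1/c$ and $\PP^2$ for $s=1/c$, and afterwards the path is constant. So $l=1$ and $s_1=1/c$.

The product of the pull-backs of this family by $\tau,\tau^2,\dots,\tau^l$ has $s_i=i/c$, as one sees from product metrics. Hence chains of every length occur.
\end{exam}

\section{Time of convergence of K\"ahler-Ricci flow}

Let $\{X_b\}$ be a holomorphic family of Fano manifolds over a complex manifold $B$, with a smooth family of initial metrics. Let $K\subset B$ be compact. After shrinking $B$ around $K$, the function $h(X_b)$ takes finitely many values. Fix $\eta>0$ smaller than all their differences, fix a Riemannian distance on $B$, and put
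\begin{align*}
d(b)&=\min\big\{1,\ \dist\big(b,\{b':h(X_{b'})<h(X_b)\}\big)\big\},\\
T_\eta(b)&=\inf\{t\ge0:E_b(t)\ge h(X_b)-\eta\}.
\end{align*}

\begin{theo}\label{time}
There is $C=C(\eta)$ such that for all $b\in K$,
\[
C^{-1}\log\frac1{d(b)}-C\ \le\ T_\eta(b)\ \le\ C\log\frac1{d(b)}+C .
\]
Given $\epsilon>0$, if $\eta$ is small enough, then $d_{GH}(X_b(t),Y(X_b))<\epsilon$ for all $b\in K$ and all $t\ge T_\eta(b)+2$.
\end{theo}

\begin{proof}
The last assertion follows from Theorem \ref{plateau}, since $[T_{\eta_j}(b_j)+2,\infty)$ is a plateau whenever $\eta_j\to0$.

Suppose that one of the inequalities fails along a sequence $b_j\to b_\infty$. We may assume that $h(X_{b_j})=c$ is constant. A holomorphic frame near $b_\infty$ gives a holomorphic map $x$ to $\cH$. For any scale $L_j\to\infty$, the variety $X_{\chi_0}$ of Theorem \ref{limit} is the reduction $\tilde x$ of the sequence $x(b_j)$. Thus $e_0=h(\tilde x)$.

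If the upper bound fails, we may assume that $L_j:=T_\eta(b_j)\to\infty$ and $\log d(b_j)=o(L_j)$. Then $e_0\le c-\eta$, so $\tilde x$ lies in the closed set $\{h\le c-\eta\}$. Let $f_1,\dots,f_r$ be equations for this set in an affine chart containing $x(b_\infty)$. For some $\kappa>0$ we have $|f_i(x(b_j))|\le e^{-\kappa L_j}$ along $\mathcal U$. The \L ojasiewicz inequality for the holomorphic functions $f_i\circ x$ gives $d(b_j)\le Ce^{-\kappa'L_j}$ with $\kappa'>0$, a contradiction.

If the lower bound fails, we may assume that $L_j:=-\log d(b_j)\to\infty$ and $T_\eta(b_j)=o(L_j)$. Then $e_0\ge c-\eta$. Choose $b_j'$ within distance $2e^{-L_j}$ of $b_j$ with $h(X_{b_j'})<c$. By the choice of $\eta$, all $x(b_j')$ lie in a closed set $\{h\le c'\}$ with $c'<c-\eta$. The sequences $x(b_j)$ and $x(b_j')$ have the same reduction. Hence $e_0\le c'$, again a contradiction.
\end{proof}

\section{Appendix 1}

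The following is a form of the roughness of exponential dichotomies (cf. \cite{Co}).

\begin{lem}\label{split}
Given a real diagonal matrix $\Lambda$ and $\epsilon>0$, there is $\delta>0$ with the following property. Let $\langle\cdot,\cdot\rangle_t$, $t\in[a,b]$, $b\le\infty$, be a smooth path of inner products on $V$. Suppose that $\|\dot\Theta_t\|_t\le\delta$, and that the ordered eigenvalues of $\Theta_t$ are within $\delta$ of those of $\Lambda$. Let $\Pi_\lambda(t)$ be the spectral projection for the eigenvalues near $\lambda$. Then there is a decomposition $V=\bigoplus V_\lambda$, with $\dim V_\lambda=\operatorname{rank}\Pi_\lambda$, such that
\[
\|\sigma-\Pi_\lambda(t)\sigma\|_t\le\epsilon\|\sigma\|_t\qquad\text{for all $t$ and all }\sigma\in V_\lambda .
\]
\end{lem}

\begin{proof}
Assume $b<\infty$. The case $b=\infty$ follows by taking a limit in the Grassmannians. Let $c$ be the midpoint of two consecutive eigenvalues of $\Lambda$, and let $\Pi_c^\pm(t)$ be the spectral projections above and below $c$. The contour integral formula gives $\|\dot\Pi_c^\pm\|\le C\delta$. For a fixed $\sigma$ put $p_\pm=\|\Pi_c^\pm\sigma\|_t^2$. There is $\gamma>0$, depending only on $\Lambda$, such that
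\begin{align*}
\dot p_+&\le-(c+\gamma)p_++C\delta\sqrt{p_+(p_++p_-)},\\
\dot p_-&\ge-(c-\gamma)p_--C\delta\sqrt{p_-(p_++p_-)}.
\end{align*}
Fix a small $\kappa>0$. If $\delta$ is small enough, $p_+/p_-$ is strictly decreasing whenever it equals $\kappa$ or $\kappa^{-1}$. Hence $p_+\le\kappa p_-$ for all $t$ on the range $V_c^-$ of $\Pi_c^-(a)$. Likewise $p_-\le\kappa p_+$ for all $t$ on the range $V_c^+$ of $\Pi_c^+(b)$.

Let $c'<\lambda<c''$ be the adjacent midpoints, and put $V_\lambda=V_{c'}^+\cap V_{c''}^-$. For an extreme eigenvalue, omit the missing condition. Counting dimensions gives $\dim V_\lambda\ge\operatorname{rank}\Pi_\lambda$, and on $V_\lambda$ we have $\|\sigma-\Pi_\lambda\sigma\|_t^2\le2\kappa\|\sigma\|_t^2$. For small $\kappa$ it follows that the dimensions are equal and the sum is direct.
\end{proof}

\section{Appendix 2}

The next lemma is the form of Luna's slice theorem that we use. Compare \cite{Do,CSW,LWX}.

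\begin{lem}\label{slice}
Let a connected reductive group $G$, with maximal compact subgroup $U$, act linearly on a projective space $\PP$. Suppose that the stabilizer $S$ of $y\in\PP$ is reductive. Then there are an open neighborhood $\Omega$ of $U\cdot y$ and a continuous map $q:\Omega\to\C^r$, vanishing on $U\cdot y$, such that:
\begin{enumerate}
\item $q$ is constant along any path $g(t)p$ in $\Omega$, where $g(t)$ is continuous in $G$;
\item if $q(p)=0$, a one-parameter subgroup of $G$ degenerates $p$ to a point of $G\cdot y$.
\end{enumerate}
The conclusion of {\rm(2)} also holds for any $p\in\PP$ with $y\in\overline{G\cdot p}$.
\end{lem}

\begin{proof}
As $S$ is reductive, $y$ is the origin of an $S$-invariant affine chart on which $S$ acts linearly. Let $Q$ be an invariant complement in this chart to the tangent space of $G\cdot y$. The equivariant map $G\times_SQ\to\PP$ is injective on the zero section and a local biholomorphism along it. So it maps a neighborhood $\widetilde\Omega$ of the compact set $U\cdot[1,0]$ biholomorphically onto a neighborhood $\Omega$ of $U\cdot y$. Homogeneous generators of positive degree of $\C[Q]^S$ define a $G$-invariant map on $G\times_SQ$. Let $q$ be the induced map on $\Omega$.

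If $\tilde p\in\widetilde\Omega$ and $g$ is near the identity, then $g\tilde p\in\widetilde\Omega$. So $q$ is locally constant along the paths in (1). If $q(p)=0$, then $p=gz$ with $z$ in the null cone of $Q$, and (2) follows from the Hilbert-Mumford criterion for $S$.

Finally, if $y\in\overline{G\cdot p}$, the curve selection lemma gives a continuous path in $G\cdot p$ tending to $y$. It lifts to a continuous path in $G$. By (1), $q$ vanishes near the end of the path, so (2) applies to a point of $G\cdot p$, and hence by conjugation to $p$.
\end{proof}

\section{Appendix 3}

This lemma is needed only when $X_0$ is singular.

\begin{lem}
Every family $\cX\to\Delta$ as in Theorem \ref{main} has tame initial metrics for small $\tau\ne0$.
\end{lem}

\begin{proof}
Let $\omega_{FS}=\sqrt{-1}\partial\db\varphi_{FS}$ on $X_\tau$. We use three uniform estimates from \cite[Sections 1--4]{DGG}; see also \cite{PT} for Fano families. There are $\alpha>0$, $p>1$ and $C$, independent of $\tau$, such that:
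\begin{itemize}
\item $\int e^{-\alpha\psi}\omega_{FS}^n\le C$ for every $\omega_{FS}$-psh function $\psi$ with $\sup\psi=0$;
\item the density $e^{-\varphi_{FS}}/\omega_{FS}^n$ has norm at most $C$ in $L^p(\omega_{FS}^n)$;
\item for any $p'>1$, a bound in $L^{p'}(\omega_{FS}^n)$ for the density of $(\omega_{FS}+\sqrt{-1}\partial\db\psi)^n$ gives a uniform bound for $\operatorname{osc}\psi$.
\end{itemize}
The mass of $e^{-\varphi_{FS}}$ is bounded above by the second estimate. It is bounded below by the contribution from a neighborhood of a smooth point of $X_0$.

Consider Aubin's continuity path
\[
\omega^n=c\,e^{-\beta\psi}e^{-\varphi_{FS}},\qquad\omega=\omega_{FS}+\sqrt{-1}\partial\db\psi,\qquad\sup\psi=0 .
\]
The constant $c$ is bounded above, since $\psi\le0$. By H\"older's inequality, the three estimates bound $\psi$ uniformly for $0\le\beta\le\beta_0$, where $\beta_0>0$ is independent of $\tau$. So there is a solution at $\beta=\beta_0$, with $|\psi|\le C$ and
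\[
\Ric(\omega)=\beta_0\omega+(1-\beta_0)\omega_{FS}.
\]
The Chern-Lu inequality for the embedding in projective space gives $\omega_{FS}\le C\omega$. Hence $\beta_0\omega\le\Ric(\omega)\le C\omega$, and Myers' theorem and the fixed volume bound the Sobolev constant. The Ricci potential is $(1-\beta_0)\psi$ plus a bounded constant, so $u$ and $\Delta u$ are bounded. The gradient estimate for the Poisson equation then bounds $\nabla u$. Thus these metrics are tame.
\end{proof}

\end{document}
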